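# The non-tempered Gan–Gross–Prasad problem for L-packets of Arthur type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a p-adic field, we determine exactly which pairs of representations in L-packets of Arthur type carry a Bessel or Fourier–Jacobi functional. The criterion is the relevance condition of Gan, Gross and Prasad with one explicit correction. In particular, relevance implies distinction in the Fourier–Jacobi case, and we classify all counterexamples to the converse.

## 1. Introduction

Let $(M,N)$ be a pair of A-parameters for one of the restriction problems of [GGP1]: orthogonal, Hermitian, skew-Hermitian or symplectic–metaplectic. Gan, Gross and Prasad [GGP2, §1 and Conj. 6.1] conjectured that the associated Vogan L-packet contains a distinguished pair if and only if $(M,N)$ is *relevant*. They also conjectured that this pair is unique and is given by their root-number recipe.

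Over p-adic fields the following was known.

- The tempered case is due to Waldspurger, Beuzart-Plessis, Gan–Ichino and Atobe [Wa2, BP, GI, At1].
- The analogue for $\mathrm{GL}_n$ is due to Gurevich (necessity) and Chan [Gu, Ch].
- Chen, Chong and Wang [CCW] proved that relevance is sufficient in the Bessel case, assuming some expected properties of A-packets of inner forms. They proved necessity for co-tempered parameters and in some other special cases. They also showed that necessity fails in general, and proposed conjectural repairs.

No exact criterion was known. To my knowledge, only special cases of the Fourier–Jacobi problem had been treated (see for example [HK]).

Let $\delta=\rho\boxtimes S_a$ be an irreducible bounded representation of the Weil–Deligne group. Let $m_x(\delta)$ and $n_x(\delta)$ be the multiplicities of $\delta|\cdot|^x$ in the L-parameters attached to $M$ and $N$, normalized as in §2.1. Call $\delta$ *good for $M$* if it is conjugate-self-dual of the same sign as $M$. Put
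$$e(\delta)=\begin{cases}1&\text{if $\delta$ is good for $M$ and } m_0(\delta)=m_1(\delta)=n_{1/2}(\delta)+1,\\0&\text{otherwise,}\end{cases}$$
and $e(\rho\boxtimes S_0)=0$. Say that $C(M,N)$ holds if, for all $\delta=\rho\boxtimes S_a$,
$$\begin{aligned}
m_x(\delta)&\le n_{x-1/2}(\delta)\qquad (x\ge 3/2),\\
m_1(\delta)-e(\delta)&\le n_{1/2}(\delta),\\
m_{1/2}(\delta)+e(\rho\boxtimes S_{a-1})+e(\rho\boxtimes S_{a+1})&\le n_0(\delta).
\end{aligned}$$
Write $d(\pi,\sigma)$ for the dimension of the space of Bessel or Fourier–Jacobi functionals. Write $\pi_0$ for the tempered part of the Langlands data of $\pi$.

**Theorem A.** *Consider any of the four restriction problems, in any corank, over a non-archimedean local field of characteristic $0$. Let $\pi,\sigma$ lie in the L-packets attached to $M,N$. Then $d(\pi,\sigma)\neq0$ if and only if $d(\pi_0,\sigma_0)\ne0$ and both $C(M,N)$ and $C(N,M)$ hold.*

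Relevance is equivalent to
$$m_x\le n_{x-1/2}\quad\text{and}\quad n_x\le m_{x-1/2}\qquad\text{for all }x\ge 1/2. \tag{1}$$
Indeed, the summands $M_i^+$ and $M_i^-$ of [GGP2, §3] are forced to have multiplicities $n_{(i+1)/2}-m_{(i+2)/2}$ and $m_{i/2}-n_{(i+1)/2}$, and symmetrically for $N$. Under (1) the corrections $e$ vanish.

**Corollary B.** *Use special orthogonal groups in the orthogonal case. The sum of $d(\pi,\sigma)$ over the members of the Vogan L-packet on relevant pure inner forms is $1$ if $C(M,N)$ and $C(N,M)$ hold, and $0$ otherwise. The distinguished member is given by the root-number recipe. In particular, relevance implies distinction in all four cases.*

The exact criterion is new in all four cases. Sufficiency of relevance is new in the two Fourier–Jacobi cases. We use the local Langlands correspondence, but no theory of A-packets. Archimedean fields, and members of A-packets outside the L-packet, are not treated.

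**Example.** Write $[b]$ for the $b$-dimensional representation of the Arthur $\mathrm{SL}_2$. The pair $M=[3]\oplus[3]$, $N=[2]\oplus S_2$ satisfies the criterion but is not relevant. Its distinguished member lives on the split groups $\mathrm{SO}_6\supset \mathrm{SO}_5$, so restricting to split forms does not restore necessity. This case can be checked by hand: $1_{\mathrm{GL}_3}\rtimes1$ restricts to $1_{\mathrm{GL}_2}\rtimes 1$, which is the sum of the types VIc and VId of [RS], and VIc has parameter $N$.

**Method.** The starting point is the idea of Loeffler [Lo] for $\mathrm{GSp}_4\times\mathrm{GL}_2$. Multiplicity one persists for a *reducible* standard module [MW2]. The unique functional then descends to the non-generic quotient exactly when it is the closed-orbit functional given by an *exceptional pole*. We apply this to each of the two standard modules separately (Proposition 3.3). Section 4 generalizes Loeffler's description of exceptional poles by summands of the parameter. The correction $e$ comes from an intertwining-operator computation in §5. Our use of derivatives of Speh representations follows [Ch]. A reduction to the situation of §4 also appears in [CCW].

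## 2. Setting and quoted results

### 2.1 Conventions

Let $E=F$ or let $E/F$ be quadratic, with conjugation $c$. Fix two towers of groups $G(V)$ of one of the following kinds.

- **(B)** The full isometry groups of two Witt towers of quadratic or Hermitian spaces which differ by a line.
- **(FJ)** Two copies of one Witt tower of skew-Hermitian spaces, with a fixed Weil representation $\omega$. If $E=F$, take $\mathrm{Sp}$ in the first tower and genuine representations of $\mathrm{Mp}$ in the second.

For finite length representations $\pi$ of $G(V)$ and $\sigma$ of $G(W)$ in opposite towers, $d(\pi,\sigma)=d(\sigma,\pi)$ is defined as in [GGP1, §12]. It is at most $1$ for irreducible representations [AGRS, Su, GGP1].

Call $(\pi,\sigma)$ *basic* if $\dim V=\dim W+1$ in case (B), or $\dim V=\dim W$ in case (FJ). Then $d(\pi,\sigma)$ counts invariant pairings of $\operatorname{Res}\pi$ with $\sigma$, where $\operatorname{Res}\pi$ is $\pi|_{G(W)}$ or $\pi\otimes\omega^\vee$ respectively.

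We write $\times$ and $\rtimes$ for normalized induction. In the second tower, $\tau\rtimes\sigma$ means the usual induction of $\tau^c\mu\otimes\sigma$. Here $\mu$ is trivial in case (B), and in case (FJ) it is the unitary character of $\mathrm{GL}_k$ occurring in the mixed model of $\omega$. Accordingly, for unitary groups in the second tower we replace the usual parameter $\phi$ by $(\phi\otimes\mu^{-1})^\vee$. For $\mathrm{Mp}$ we use the parameter relative to the additive character of $\omega$. Parameters in the two towers then have opposite signs, and all statements below are symmetric in the towers.

For a representation $\tau$ of $\mathrm{GL}_k(E)$, put $\tau_s=\tau|\det|_E^s$ and $\tau^\theta=(\tau^c)^\vee$. Let $\tau^m$ be the $m$-fold product and $\tau^{(j)}$ the Bernstein–Zelevinsky derivative [BZ]. An irreducible $\tau$ has *exponent* $s$ if $\tau_{-s}$ has unitary central character. The letter $\delta=\mathrm{St}(\rho,a)$ always denotes a unitary discrete series, identified with $\rho\boxtimes S_a$. We put
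$$\delta^\flat=\mathrm{St}(\rho,a+1)\times\mathrm{St}(\rho,a-1).$$

Let $r(\sigma)=\bigoplus_{k\ge0}r_k(\sigma)$, where $r_k$ is the Jacquet module for the Levi subgroup $\mathrm{GL}_k\times G(W')$ and $r_0(\sigma)=1\otimes\sigma$. An irreducible $\pi$ has L-parameter $\phi_\pi$ and standard module
$$I(\pi)=(\delta_1)_{s_1}\times\dots\times(\delta_l)_{s_l}\rtimes\pi_0,\qquad s_1\ge\dots\ge s_l>0.$$
It is the unique irreducible quotient of $I(\pi)$ and occurs there once. We call the $s_i$ the exponents of $\pi$. We use $m_x$ for $\pi$ and $n_x$ for $\sigma$, and write $C(\pi,\sigma)$ accordingly.

The parameter $\phi_\pi$ is of Arthur type exactly when it equals $\bigoplus_{x\in\frac12\mathbb Z}\phi_{|x|}|\cdot|^x$, where the $\phi_x$ are bounded, $\phi_{x+1}\subset\phi_x$, and $\phi_x$ is conjugate-self-dual of sign $(-1)^{2x}\operatorname{sign}(\phi_\pi)$. We then say that $\pi$ is of Arthur type.

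### 2.2 Quoted results

For general linear groups we use the following.

**(G1)** [Ze] For $0\le s-t\le1$, the product $\delta_s\times\delta'_t$ is irreducible unless $\delta=\delta'$ and $s-t=1$. The representation $\delta_s\times\delta_{s-1}$ has length two. Its generic subrepresentation is $\delta^\flat_{s-1/2}$, and we call its quotient $u(\delta,s)$.

**(G2)** [Ta, Be, LM] The representation $u(\delta,\frac12)$ is unitary and its powers are irreducible. The derivative $u(\delta,s)^{(j)}$ vanishes if $\delta^{(j)}=0$. Otherwise it is the Langlands quotient of $(\delta_s)^{(j)}\times\delta_{s-1}$. A nonzero $\delta^{(j)}$ with $0<j<\deg\delta$ has positive exponent.

**(G3)** [MW1, Part I] The standard intertwining operator $\delta_s\times\delta\to\delta\times\delta_s$ has a simple pole at $s=0$. Its inverse has a simple pole at $s=1$.

For classical groups we use the following standard consequences of Harish-Chandra's theory [Wa1, Li] and the local Langlands correspondence (see [AG, §3 and App. B], [GS], [Mo]). Let $\sigma$ be irreducible and tempered.

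**(T1)** The representation $\delta\rtimes\sigma$ is irreducible unless $\delta$ is good for $\phi_\sigma$ and does not occur in it. In that case it is a sum of two inequivalent irreducibles. Its summands have parameter $\phi_\sigma\oplus\delta\oplus\delta^\theta$. Every tempered representation whose parameter contains $\delta\oplus\delta^\theta$ arises in this way.

**(T2)** If $\delta=\delta^\theta$, the standard operator $\delta_s\rtimes\sigma\to\delta_{-s}\rtimes\sigma$ has a simple pole at $0$ when $\delta\rtimes\sigma$ is irreducible. Otherwise it is regular and invertible at $0$.

**(T3)** If $\delta\otimes\xi$ is an irreducible subquotient of $r(\sigma)$, then $\xi$ is tempered and $\phi_\sigma=\phi_\xi\oplus\delta\oplus\delta^\theta$.

**(T4)** The cuspidal support of $\sigma$ has exponents in $\frac12\mathbb Z$. A standard module with all exponents $<\frac12$ is irreducible, since its parameter is generic [MW2, GI, At1].

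Composing the contragredient with the MVW involution gives an exact contravariant functor $X\mapsto X^*$. It fixes irreducibles, and $(\tau\rtimes X)^*=\tau^\theta\rtimes X^*$ for irreducible $\tau$ [AG, §2].

**Lemma 2.1.** *Let $I=(\delta_1)_{s_1}\times\dots\times(\delta_l)_{s_l}\rtimes\sigma_0$, with $\sigma_0$ tempered and $0\le s_i\le s$. In every irreducible subquotient $\beta\otimes\xi$ of $r_k(I)$ with $k>0$, the exponent of $\beta$ is at least $-s$. If $s>0$, the part of exponent $-s$ is filtered by the representations*
$$\Big(\mathop{\times}_{i\in S}\delta_i^\theta\Big)_{-s}\otimes I_S,\qquad S\subset\{i:s_i=s\},$$
*where $I_S$ is obtained from $I$ by deleting the factors in $S$.*

*Proof.* By the geometric lemma, $\beta$ is built from three kinds of pieces. Pieces from $r(\sigma_0)$ have exponent $\ge0$. Left pieces of Jacquet modules of $(\delta_i)_{s_i}$ have exponent $\ge s_i$. The $\theta$-duals of right pieces have exponent $\ge-s_i$, with equality only for the whole of $(\delta_i)_{s_i}$. ∎

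## 3. Restricting induced representations

Let $\tau$ be a finite length representation of $\mathrm{GL}_k(E)$, and suppose that $(\tau\rtimes\pi,\sigma)$ is basic. Then $\operatorname{Res}(\tau\rtimes\pi)$ has a filtration with graded pieces $F_0$ (a quotient), $F_1,\dots,F_k$ (a submodule). The piece $F_j$ is parabolically induced from
$$(\tau^{(j)})_{1/2}\otimes\Gamma_j. \tag{2}$$
Here $\Gamma_0=\operatorname{Res}\pi$, and $F_0=0$ if $W$ has no isotropic $k$-space. For $j\ge1$, $\Gamma_j$ is compactly induced from a Bessel or Fourier–Jacobi subgroup. For every $j$, the invariant pairings of $\Gamma_j$ with $\xi$ form a space of dimension $d(\pi,\xi)$.

This is the computation in [GGP1, proofs of Thms 15.1 and 16.1] and [MW2, §1.4]. The quotient $F_0$ comes from the closed orbit in case (B), and from evaluation at $0$ in the mixed model in case (FJ). The kernel is compactly induced from the restriction of $\tau$ to the mirabolic subgroup, to which one applies the Bernstein–Zelevinsky filtration. In (2), the normalization of the derivative contributes the twist $j/2$. The modulus characters, together with $\omega$ in case (FJ), contribute $(1-j)/2$.

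By Frobenius reciprocity, pairings of $F_j$ with $\sigma$ are pairings of (2) with $r_{k-j}(\sigma)$. With our conventions, a constituent $\alpha$ of $(\tau^{(j)})_{1/2}$ pairs with $\alpha^\theta$.

Call a unitary character $\chi$ of $E^\times$ *auxiliary* if $\chi$ and $\chi^\theta$ lie in distinct inertial classes that do not occur in the other representations under discussion. Induction by such a character preserves irreducibility.

**Lemma 3.1.** *For auxiliary $\chi$ we have $d(\chi\rtimes\pi,\sigma)=d(\pi,\sigma)$.*

*Proof.* Suppose first that $\dim V<\dim W$. Choose a product $\tau$ of auxiliary characters, ending in $\chi$, such that $(\tau\rtimes\pi,\sigma)$ is basic. The $F_j$ with $j<k$ lie in Bernstein blocks not meeting $\sigma^\vee$, so $d(\tau\rtimes\pi,\sigma)=d(\pi,\sigma)$. The same argument applied to $\chi\rtimes\pi$ gives $d(\tau\rtimes\pi,\sigma)=d(\chi\rtimes\pi,\sigma)$.

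In the remaining case we may therefore enlarge $\sigma$ until $(\pi,\sigma)$ is basic. In case (B), three applications of the first paragraph give
$$d(\chi\rtimes\pi,\sigma)=d(\chi\rtimes\pi,\chi'\rtimes\sigma)=d(\pi,\chi'\rtimes\sigma)=d(\pi,\sigma).$$

In case (FJ), realize $\chi\rtimes\pi$ on the space of isotropic lines. The Jacobi group $G(W)\ltimes H$ fixes a line $l_0$ and has at most three orbits. Apply the exact functor $X\mapsto(X\otimes\omega^\vee)_H$.

- The orbit $\{l_0\}$ contributes $0$, because the centre of $H$ acts trivially on the fibre.
- The other lines in $l_0^\perp$ form the orbit of a line $l\subset W$. The subgroup $l\subset H$ acts trivially on the fibre, and the $l$-coinvariants of $\omega^\vee$ are given by evaluation at $0$. So this contribution is parabolically induced, with $\mathrm{GL}_1$ acting through $\chi$ up to the twists fixed above. Its blocks do not meet $\sigma^\vee$.
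- The group $H$ acts simply transitively on the open orbit, which contributes $\pi\otimes\omega^\vee$.

This proves the lemma. ∎

From now on $\varepsilon^2=0$, and $\delta_{s+\varepsilon}$ is the first-order deformation of $\delta_s$ over $\mathbb C[\varepsilon]$.

**Lemma 3.2.** *The following hold in every corank.*

*(a) If $r(\sigma)$ is filtered by representations $\beta_i\otimes\xi_i$ with $\beta_i$ irreducible, then*
$$d(\tau\rtimes\pi,\sigma)\le\sum_{i,j}\dim\operatorname{Hom}\big((\tau^{(j)})_{1/2},\beta_i^\theta\big)\,d(\pi,\xi_i).$$

*(b) Let $\tau$ be irreducible. If $r(\sigma)$ surjects onto $(\tau^\theta)_{-1/2}\otimes X$ and $d(\pi,X)\ne0$, then $d(\tau\rtimes\pi,\sigma)\neq0$.*

*(c) If $d(\pi,\sigma)\ne0$, then $d(\delta_s\rtimes\pi,\sigma)\ge1$ and $d(\delta_{s+\varepsilon}\rtimes\pi,\sigma)\ge2$ for every $s$.*

*Proof.* By Lemma 3.1 we may add auxiliary characters to $\pi$ or $\sigma$ and assume that we are in the basic case. Terms of $r(\chi\rtimes\sigma)$ with $\chi$ or $\chi^\theta$ in the general linear factor do not contribute to (a). Then (a) follows from (2), and (b) follows from the quotient $F_0$.

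For (c), let $q$ be the order of the residue field of $E$, and consider the family $\delta_{s+t}\rtimes\pi$ over $R=\mathbb C[q^{\pm t}]$. Its piece $F_k=R\otimes\Gamma_k$ has a nonzero map to $R\otimes\sigma^\vee$. For $j<k$, the module $\operatorname{Ext}^1(F_j,R\otimes\sigma^\vee)$ is killed by a nonzero element of $R$. To see this, apply second adjointness. A central uniformizer of $\mathrm{GL}_{k-j}$ acts on the first argument by a nonconstant monomial. On the second it satisfies a polynomial with constant coefficients.

So a nonzero multiple of our map extends to the whole family. Divide it by the largest power of $q^{-t}-1$ that divides all its values. Reducing modulo $t$ and $t^2$ gives (c). ∎

**Proposition 3.3.**

*(a) Let $s\ge0$, and let $Y$ be a subquotient of a representation as in Lemma 2.1. Then $d(\delta_s\rtimes X,Y)\le d(X,Y)$.*

*(b) For irreducible $\pi,\sigma$ we have $d(I(\pi),I(\sigma))=d(\pi_0,\sigma_0)\le1$.*

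*(c) We have $d(\pi,\sigma)\ne0$ if and only if $d(\pi,I(\sigma))\neq0$ and $d(I(\pi),\sigma)\ne0$.*

*Proof.* For $j<\deg\delta$, the exponent of $(\delta^{(j)})_{s+1/2}$ exceeds $s$. So (a) follows from Lemmas 2.1 and 3.2(a).

For (b), which is the formula of [MW2, §1.3], use (a) repeatedly to remove a factor of largest exponent. This gives one inequality, and Lemma 3.2(c) gives the other.

For (c), suppose both one-sided functionals exist. By (b) they pull back to proportional functionals on $I(\pi)\otimes I(\sigma)$. This functional kills both kernels, so it descends to $\pi\otimes\sigma$. The converse is clear. ∎

## 4. Exponent one half

**Proposition 4.1.** *Let $\pi$ be of Arthur type with exponents $\le\frac12$. Let $\sigma$ be irreducible and tempered, with $d(\pi_0,\sigma)=1$. Then $d(\pi,\sigma)\ne0$ if and only if $m_{1/2}\le n_0$.*

Write $I(\pi)=\tau_{1/2}\rtimes\pi_0$ with $\tau$ tempered. Since $\pi$ is of Arthur type, one of the following holds.

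- **(I)** We have $\tau=\delta\times\delta^\theta\times\tau'$. Let $\pi'$ be the Langlands quotient of $\tau'_{1/2}\rtimes\pi_0$, and put $u=u(\delta,\frac12)$.
- **(II)** The representation $\tau$ is a product of distinct $\delta$, each good for $\phi_\sigma$.

**Lemma 4.2.** *The representation $\pi$ is unitary. In case (I) it is a direct summand of $u\rtimes\pi'$.*

*Proof.* In case (II), $\tau_s\rtimes\pi_0$ is irreducible and Hermitian for $0\le s<\frac12$, by (T1) and (T4). So $\pi$ lies at the end of a complementary series and is unitary.

In case (I), $\pi$ is a quotient of $\delta_{1/2}\times(\delta^\theta)_{1/2}\rtimes\pi'$. This has the same constituents as $(u\rtimes\pi')\oplus(\delta^\flat\rtimes\pi')$. Since $r(\pi)$ contains $(\tau^\theta)_{-1/2}\otimes\pi_0$, Lemma 2.1 shows that $\pi$ does not occur in $\delta^\flat\rtimes\pi'$. By induction $u\rtimes\pi'$ is unitary, and the lemma follows. ∎

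The next two lemmas concern one $\delta=\delta^\theta$ and a tempered $\pi_0$. Put
$$I^{\pm}=\delta_{\pm1/2}\rtimes\pi_0,\qquad I_\varepsilon^\pm=\delta_{\pm(1/2+\varepsilon)}\rtimes\pi_0.$$
Let $J:I^+_\varepsilon\to I^-_\varepsilon$ be the standard operator. Modulo $\varepsilon$, its image is the Langlands quotient $\pi$. Call its kernel modulo $\varepsilon$ $K$.

**Lemma 4.3.** *For every $g\in I^-$ there is $f\in I^+_\varepsilon$ whose reduction lies in $K$ and which satisfies $Jf=\varepsilon g$.*

*Proof.* By (T4) and Lemma 2.1, a non-tempered constituent of $I^+$ has a term of exponent $-\frac12$ in its Jacquet module. There is only one such term in $r(I^+)$, and it belongs to $\pi$. Hence $K$ is tempered. So is $\widetilde K=\ker J$, which is an extension of a submodule of $K$ by $\varepsilon K$.

We claim that $\varepsilon\widetilde K=0$. Write $\delta=\mathrm{St}(\rho,a)$. Represent the cuspidal support of $I^+$ by $\rho_1\otimes\dots\otimes\rho_l\otimes\pi_{\rm cusp}$ with all exponents $\ge0$, and let $t_i$ be the coordinate that twists $\rho_i$. The sum $\zeta$ of those $t_i$ with $\rho_i\cong\rho|\det|^{a/2}$ is invariant under the stabilizer of this support. So it is an element of the completed Bernstein centre.

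The segment of $\delta_{1/2}$ contains $\rho|\det|^{a/2}$ but not $\rho|\det|^{-a/2}$. Hence $\zeta$ acts on $I^+_\varepsilon$ by $\varepsilon$. On the other hand, let $D$ be a discrete series of a Levi subgroup $L$ with this cuspidal support. Then $\zeta$ acts by zero on the formal family induced from the unramified twists of $D$. Indeed, a centred segment contains both or neither of $\rho|\det|^{\pm a/2}$, and their contributions cancel.

Suppose that $\varepsilon\widetilde K$ has an irreducible submodule, and embed it in some $\operatorname{Ind}D$. This embedding extends to a map $\widetilde K\to\operatorname{Ind}(D\otimes\mathcal P)$, where $\mathcal P$ is the space of polynomial functions on the lattice $L/L^1$. To see this, note that for tempered $X$ of finite length, $\operatorname{Hom}(X,\operatorname{Ind}(D\otimes\mathcal P))$ is the part of $\operatorname{Hom}_{L^1}(X^w,D)$ on which $L/L^1$ acts unipotently. Here $X^w$ is the weak constant term [Wa1, §III.3]. This is exact in $X$, because square-integrable representations of $L^1$ split off from admissible tempered ones.

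The extended map kills $\zeta\widetilde K=\varepsilon\widetilde K$. This contradiction proves the claim.

The claim says that the map $K\to I^-/\pi$ induced by $\varepsilon^{-1}J$ is injective. The two sides have the same length, so it is bijective. Since $J(\varepsilon I^+)=\varepsilon\pi$, the lemma follows. ∎

**Lemma 4.4.** *Let $\sigma$ be irreducible and tempered. If $\delta$ is good for $\phi_\sigma$ and does not occur in it, then $d(\pi,\sigma)=0$.*

*Proof.* Suppose $d(\pi,\sigma)\ne0$, so that $d(\pi_0,\sigma)=1$. By Lemma 3.1 we may assume that $(\sigma,\pi_0)$ is basic. Write $\delta\rtimes\sigma=\sigma_+\oplus\sigma_-$. By Proposition 3.3 and Lemma 3.2(c), we can choose the labels so that $d(\sigma_+,I^+)=1$ and $d(\sigma_-,I^+)=0$.

Let $Y$ be the preimage of $\sigma_-$ in $\delta_\varepsilon\rtimes\sigma$. Its constituents are $\sigma_-,\sigma_-,\sigma_+$, so $d(Y,I^+)\le1$. By Lemma 3.2(c),
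$$d(Y,\pi)\ge d(\delta_\varepsilon\rtimes\sigma,\pi)-d(\sigma_+,\pi)\ge1 .$$
Hence every invariant pairing on $Y\times I^+$ kills $Y\times K$. (In case (FJ) we suppress the variable in $\omega^\vee$.)

The quotient $F_0$, combined with the functional for $(\sigma,\pi_0)$, gives an invariant $\mathbb C[\varepsilon]$-bilinear pairing
$$b:(\delta_\varepsilon\rtimes\sigma)\times I_\varepsilon^-\to\mathbb C[\varepsilon].$$
Its reduction $b_0$ is nonzero on $\sigma_-\times I^-$, because evaluation at $1$ maps $\sigma_-$ onto $\delta\otimes\sigma$.

For $v\in Y$, the value $b(v,Jf)$ is divisible by $\varepsilon$, since $d(\sigma_-,I^+)=0$. So $\varepsilon^{-1}b(v,Jf)$ is an invariant pairing on $Y\times I^+$, and it kills $Y\times K$. Taking $f$ as in Lemma 4.3 gives $b_0(\sigma_-,g)=0$ for every $g\in I^-$, a contradiction. ∎

*Proof of Proposition 4.1.* We induct on the number of factors of $\tau$. The case of no factors is trivial.

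*Case (I), necessity.* By Lemma 4.2, $d(u\rtimes\pi',\sigma)\ne0$. By (G2), every nonzero $(u^{(j)})_{1/2}$ has positive exponent, except for one, which equals $\delta$. By Lemma 3.2(a), $r(\sigma)$ has a constituent $\delta^\theta\otimes\xi$ with $d(\pi',\xi)\ne0$. Now apply (T3) and induction.

*Case (I), sufficiency.* By (T1), $\sigma$ is a summand of $\delta^\theta\rtimes\sigma'$ with $\sigma'$ tempered. Proposition 3.3(a) gives $d(\pi_0,\sigma')=1$, so $d(\pi',\sigma')\ne0$ by induction. Put $X=\delta_{1/2}\rtimes\pi'$. Then $d(X,\sigma')\ne0$ by Lemma 3.2(c), and
$$\pi\subset u\rtimes\pi'\subset\delta_{-1/2}\rtimes X .$$

As a quotient of a standard module, $X$ has a unique maximal submodule $X_1$. The representation $\pi$ occurs once in $\delta_{-1/2}\rtimes X$, and it occurs in $\delta_{-1/2}\rtimes(X/X_1)$. So it is not contained in $\delta_{-1/2}\rtimes X_1$. Hence the Frobenius map $r(\pi)\to\delta_{-1/2}\otimes X$ is surjective.

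Lemma 3.2(b) now gives $d(\pi,\delta^\theta\rtimes\sigma')\neq0$. By Proposition 3.3, $\sigma$ is the only summand of $\delta^\theta\rtimes\sigma'$ that pairs with $I(\pi)$. Thus $d(\pi,\sigma)\ne0$.

*Case (II), necessity.* Fix a factor $\delta$ of $\tau$. Remove all the other factors by Proposition 3.3(a), and apply Lemma 4.4.

*Case (II), sufficiency.* Let $\pi^-$ be obtained by deleting one factor $\delta_{1/2}$. By induction $d(\pi^-,\sigma)=1$. Since $\pi\subset\delta_{-1/2}\rtimes\pi^-$, Lemma 3.2(b) gives $d(\delta\rtimes\sigma,\pi)\ne0$.

As $\delta$ occurs in $\phi_\sigma$, the representation $\delta\rtimes\sigma$ is irreducible. The normalized intertwining operator then gives an involution of $\delta_\varepsilon\rtimes\sigma$ which is the identity modulo $\varepsilon$ and anticommutes with $\varepsilon$. Its eigenspaces split $\delta_\varepsilon\rtimes\sigma$ into two copies of $\delta\rtimes\sigma$. So $d(\delta_\varepsilon\rtimes\sigma,\pi)\ge2$.

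The factor $\delta$ occurs only once in $\tau$. By the proof of Lemma 2.1, applied to $\delta_{1/2}\rtimes\pi^-$, the only constituent of $r(\pi)$ with first factor $\delta_{-1/2}$ is a single $\delta_{-1/2}\otimes\pi^-$. Also $\operatorname{Hom}(\delta_{1/2+\varepsilon},\delta_{1/2})$ is one-dimensional. Lemma 3.2(a) therefore gives
$$2\le d(\delta_\varepsilon\rtimes\sigma,\pi)\le 1+2\,d(\sigma,\pi).$$
Hence $d(\pi,\sigma)\ne0$. ∎

## 5. The decomposition of $\delta\rtimes\pi$

Let $\pi$ be of Arthur type with exponents $\le1$. Let $\delta=\delta^\theta$, and suppose that $m=m_1(\delta)\ge1$. Put $h=m_0(\delta)$ if $\delta$ is good for $\phi_\pi$, and $h=m_0(\delta)+1$ otherwise. Then $h\ge m$, and $\delta\rtimes\pi_0$ is irreducible.

Write $I(\pi)=\tau\rtimes\pi_0$ with $\tau=\eta\times(\delta_1)^m$. By (G1), $\tau$ is irreducible, and $\delta$ commutes with every factor of $\eta$. Define $\pi^\sharp$ and $\pi^\flat$ by
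$$I(\pi^\sharp)=\tau\rtimes(\delta\rtimes\pi_0),\qquad I(\pi^\flat)=\eta\times(\delta_1)^{m-1}\times\delta^\flat_{1/2}\rtimes\pi_0 .$$
The representation $\pi^\sharp$ is of Arthur type, and so is $\pi^\flat$ when $\delta$ is good for $\phi_\pi$.

**Proposition 5.1.** *If $h>m$, then $\delta\rtimes\pi=\pi^\sharp$. If $h=m$, then $\delta\rtimes\pi=\pi^\sharp\oplus\pi^\flat$.*

For $\mathrm{Sp}_{2n}$ and split $\mathrm{SO}_{2n+1}$, such inductions can also be decomposed using A-packets [At2]. Our proof lets intertwining operators act on formal families, as in [KKK]. The sums (3) below are Demazure operators.

*Proof.* **Step 1: the families.** Write $\pi_0\subset\delta^k\rtimes\pi_{00}$, where $\delta$ occurs at most once in the parameter of $\pi_{00}$. Put $\kappa=1$ if $\delta\rtimes\pi_{00}$ is reducible, and $\kappa=0$ otherwise. By (T1), $h=2k+1-\kappa$. In particular $k\ge1$ if $\kappa=1$.

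Let $\mathcal O=\mathbb C[[x_0,\dots,x_k,y_1,\dots,y_m]]$. "Regular" means defined over $\mathcal O$, and $\equiv$ denotes congruence modulo its maximal ideal. Form the families
$$T'=\delta_{x_1}\times\dots\times\delta_{x_k}\rtimes\pi_{00},\qquad T=\delta_{x_0}\rtimes T',\qquad \boldsymbol\tau=\eta\times\delta_{1+y_1}\times\dots\times\delta_{1+y_m}.$$

Let $\mathfrak W$ be the group of signed permutations of $x_0,\dots,x_k$, and let $\mathfrak W'$ be the stabilizer of $x_0$. Normalized intertwining operators define semilinear actions of $\mathfrak W$ on $T$ and of $\mathfrak W'$ on $T'$. By (G3) and (T2), the simple reflections act by the standard operators multiplied by $x_{i-1}-x_i$ or by $x_k^{1-\kappa}$, up to units.

Choose signs so that each transposition is the identity modulo $x_{i-1}-x_i$. If $\kappa=0$, let the sign change of $x_k$ be the identity modulo $x_k$. If $\kappa=1$, let it act at the origin by $+1$ on the summand $\pi_0$ of $T'$.

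Consider the standard operators
$$\boldsymbol\tau\rtimes T\xrightarrow{\ A\ }\delta_{x_0}\times\boldsymbol\tau\rtimes T'\xrightarrow{\ B\ }\delta_{x_0}\times\boldsymbol\tau^\theta\rtimes T'\xrightarrow{\ C\ }\boldsymbol\tau^\theta\rtimes T .$$
They lie in the range of convergence, so they are regular. Each commutes with $\mathfrak W'$. The composite $CBA$ is the standard operator for $\boldsymbol\tau\rtimes T$. It is functorial in $T$, so it commutes with $\mathfrak W$.

Put $p(z)=\prod_j(z-y_j)$. By (G1) and (G3), the operators
$$A'=p(x_0)A^{-1},\qquad C'=p(-x_0)C^{-1}$$
are regular.

**Step 2: interpolation.** Put $Q(z)=\prod_{i=0}^k(z^2-x_i^2)$. Call $f\in\mathcal O[z]$ *admissible* if $\kappa=0$, or if $x_0\cdots x_k$ divides $f(0)$.

Let $g$ be a regular $\mathfrak W'$-invariant vector of $\boldsymbol\tau\rtimes T$ or $\boldsymbol\tau^\theta\rtimes T$. For a root $z=wx_0$ of $Q$, put $g_z=wg$. If $f$ is admissible, then
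$$\sum_{Q(z)=0}\frac{f(z)\,g_z}{Q'(z)}\quad\text{is regular.} \tag{3}$$
Indeed, all possible poles are simple. For roots $z'\ne\pm z$ we have $g_z=g_{z'}$ modulo $z-z'$, so the residues along $z=z'$ cancel. Along $x_i=0$ they cancel in the same way if $\kappa=0$. If $\kappa=1$, they vanish by admissibility.

Now let $v$ be a regular $\mathfrak W'$-invariant vector in the source of $B$. For $z=wx_0$ put
$$q_z=C^{-1}wCBv=BA\,wA^{-1}v,\qquad S(f)=\sum_{Q(z)=0}\frac{f(z)\,q_z}{Q'(z)} .$$
Note that $q_{x_0}=Bv$. Apply (3) to $g=CBv$ and to $g=A'v$. For admissible $f$ this gives
$$p(-x_0)S(f)\in\operatorname{Im}C',\qquad S(pf)\in\operatorname{Im}BA, \tag{4}$$
where the images are those of regular vectors.

The two formulas for $q_z$ show that $p(-x_0)q_z$ and $p(z)q_z$ are regular. These two multipliers are coprime unless $z=-x_0$. So $q_z$ is regular for $z\neq-x_0$.

Suppose that $f$ is admissible and divisible by $z+x_0$. Then the denominator of $S(f)$ involves only the $x_i$, and by (4) it also divides $p(-x_0)$. Hence $S(f)$ is regular. We deduce that
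$$S\big(z^\kappa(z+x_0)G\big)\equiv Bv\qquad\text{for all }G\in\mathcal O[z]\text{ with }G\equiv z^{h-1}. \tag{5}$$

By the regularity just proved, it suffices to check (5) for one such $G$. Put $Q_1=\prod_{i\ge1}(z^2-x_i^2)$. Then $S((z+x_0)Q_1)=q_{x_0}=Bv$. If $\kappa=0$, take $G=Q_1$. If $\kappa=1$, take $G=(Q_1-Q_1(0))/z$. The error term is then
$$\pm x_1\cdots x_k\cdot S\big(x_1\cdots x_k(z+x_0)\big)\equiv0 .$$

If $h>m$, take $G=z^{h-1-m}p(z)$ in (5). By (4), $Bv$ is congruent to an element of $\operatorname{Im}BA$.

If $h=m$, take $G=(p(z)-p(-x_0))/(z+x_0)$. This gives
$$Bv\equiv S(z^\kappa p)-\gamma(v),\qquad \gamma(v):=p(-x_0)S(z^\kappa), \tag{6}$$
where $S(z^\kappa p)\in\operatorname{Im}BA$ and $\gamma(v)\in\operatorname{Im}C'$.

**Step 3: $\gamma$ is nonzero at the origin.** At the origin, each non-invertible rank-one factor of $C'$ has as its image the generic subrepresentation $\delta^\flat_{-1/2}\subset\delta\times\delta_{-1}$, by (G1) and (G3). So $C'$, viewed as a map of representations of a general linear group, is bijective on Whittaker coinvariants. In particular it is nonzero. Its image lies in $\delta^\flat_{-1/2}\times(\delta_{-1})^{m-1}\times\eta^\theta$.

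Restrict $\gamma(v)$ to the hyperplane $y_1=-x_0$, on which $p(-x_0)=0$. Only the term $z=-x_0$ survives, so there
$$\gamma(v)=\pm\frac{x_0^\kappa}{Q'(x_0)}\,C'w_0CBv,$$
where $w_0$ is the sign change of $x_0$.

Up to a unit and the substitution $x_0\mapsto-x_0$, the element $w_0$ acts by the standard operator for $\delta_{x_0}\rtimes T'$ multiplied by
$$x_0^{1-\kappa}\prod_{i\ge1}(x_0^2-x_i^2)=\tfrac12x_0^{-\kappa}Q'(x_0).$$
The scalar factors cancel. By multiplicativity of standard operators, $\gamma(v)$ on this hyperplane is a unit times $C'$ applied to $(Jv)|_{x_0\mapsto-x_0}$. Here $J$ is the standard operator for the maximal parabolic induction $(\delta_{x_0}\times\boldsymbol\tau)\rtimes T'$.

By taking $v$ with small support in the big cell, we can give $(Jv)(1)$ any prescribed regular $\mathfrak W'$-invariant value $\xi\otimes t$. Choose $\xi$ with $C'\xi\not\equiv0$. Choose $t$ specializing to a nonzero vector of $\pi_0$, which is possible by averaging over $\mathfrak W'$. Then the $\pi_0$-component of $\gamma(v)$ is nonzero at the origin.

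**Step 4: specialization.** Specialize to the origin and project to the summand $\pi_0$ of $T'$. Then $\operatorname{Im}B=\delta\rtimes\pi$. The module $\operatorname{Im}BA$ is a quotient of $I(\pi^\sharp)$, and $\operatorname{Im}CBA=\pi^\sharp$.

By averaging, every vector of $\delta\times\tau\rtimes\pi_0$ lifts to a $\mathfrak W'$-invariant $v$. Steps 2 and 3 therefore give
$$\delta\rtimes\pi=\operatorname{Im}BA+Z .$$
Here $Z=0$ if $h>m$, and $Z=\operatorname{Im}B\cap\operatorname{Im}C'\ne0$ if $h=m$. In both cases $CZ=0$ and $Z\subset I(\pi^\flat)^*$.

Thus $C$ maps $\delta\rtimes\pi$ onto $\pi^\sharp$. This constituent occurs only once, because $\delta\times\tau\rtimes\pi_0$ has the same constituents as $I(\pi^\sharp)$. Since $(\delta\rtimes\pi)^*\cong\delta\rtimes\pi$, it is also a submodule. So $\delta\rtimes\pi=\pi^\sharp\oplus Z'$, where $Z'$ is the kernel of $C$ on $\delta\rtimes\pi$, and $Z'^*\cong Z'$.

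The module $\operatorname{Im}BA$ has $\pi^\sharp$ as its only irreducible quotient, so it projects to zero in $Z'$. Hence $Z'=Z$. If $Z\neq0$, its socle is $\pi^\flat$, which occurs in it once. Since $Z^*\cong Z$, we conclude that $Z=\pi^\flat$. ∎

## 6. Proof of the main results

By Proposition 3.3(b) we may assume throughout that $d(\pi_0,\sigma_0)=1$. All exponents in this section lie in $\frac12\mathbb Z$.

**Lemma 6.1.** *Let $s\ge1$, and suppose that $I(\pi)\cong(\delta_s)^m\times(\delta_{s-1})^m\rtimes X$. If $\sigma$ has exponents $\le s-\frac12$ and $d(\pi,I(\sigma))\neq0$, then $n_{s-1/2}(\delta)\ge m$.*

*Proof.* Put $u=u(\delta,s)$. By (G2), $u^m$ is the Langlands quotient of $(\delta_s)^m\times(\delta_{s-1})^m$. So $u^m\rtimes X$ is a nonzero quotient of $I(\pi)$, and it surjects onto $\pi$.

By (G2) and the Leibniz rule, every constituent of $((u^m)^{(j)})_{1/2}$ has exponent $>s-\frac12$, except for $(\delta_{s-1/2})^m$. Lemmas 3.2(a) and 2.1 show that this last representation is a product of factors of $I(\sigma)$. ∎

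**Lemma 6.2.** *If $\sigma$ has exponents $\le\frac12$, then $d(\delta\rtimes\pi,I(\sigma))\ne0$ if and only if $d(\pi,I(\sigma))\neq0$.*

*Proof.* One direction is Lemma 3.2(c). For the other, apply Lemma 3.2(a). By Lemma 2.1, only $j=\deg\delta$ and $j=0$ can contribute. The first gives $d(\pi,I(\sigma))$. The second gives copies of $d(\pi,I(\sigma'))$, where $I(\sigma)=\delta_{1/2}\rtimes I(\sigma')$. If this is nonzero, so is $d(\pi,I(\sigma))$, by Lemma 3.2(c). ∎

**Proposition 6.3.** *Let $\pi$ be of Arthur type and let $\sigma$ be irreducible. If $C(\pi,\sigma)$ holds, then $d(\pi,I(\sigma))\ne0$.*

*Proof.* We induct on the largest exponent $s$ of $\pi$. If $s\le\frac12$, use Proposition 4.1 and Lemma 3.2(c). So let $s\ge1$. By Lemma 3.2(c) we may delete all factors of $I(\sigma)$ of exponent $>s-\frac12$. This preserves $C(\pi,\sigma)$.

Suppose first that $s\ge\frac32$, or that $s=1$ and $e=0$. Write $I(\pi)=\tau_s\rtimes I(\pi^-)$, where $\pi^-$ has exponents $<s$. Since $m_s\le n_{s-1/2}$, we can write $I(\sigma)=\tau_{s-1/2}\rtimes I(\sigma')$. The condition $C(\pi^-,\sigma')$ holds, so $d(\pi^-,I(\sigma'))\ne0$ by induction. The module $r(\pi)$ surjects onto $(\tau^\theta)_{-s}\otimes\pi^-$. Lemma 3.2(b) now gives $d(\pi,I(\sigma))\neq0$.

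Now let $s=1$, with $e$ arbitrary. Apply the operation $\pi\mapsto\pi^\flat$ once for each $\delta$ with $e(\delta)=1$. The result $\widetilde\pi$ is of Arthur type and has tempered part $\pi_0$. Its multiplicities are
$$\widetilde m_1=m_1-e,\qquad \widetilde m_{1/2}(\rho\boxtimes S_a)=m_{1/2}(\rho\boxtimes S_a)+e(\rho\boxtimes S_{a-1})+e(\rho\boxtimes S_{a+1}). \tag{7}$$
The condition $C(\pi,\sigma)$ says that $\widetilde m_1\le n_{1/2}$ and $\widetilde m_{1/2}\le n_0$. So $d(\widetilde\pi,I(\sigma))\ne0$ by the previous paragraph. At each step $h=m$, so $\pi^\flat$ is a summand of $\delta\rtimes\pi$ by Proposition 5.1. Repeated use of Lemma 6.2 gives $d(\pi,I(\sigma))\neq0$. ∎

**Proposition 6.4.** *Let $\pi$ be of Arthur type with exponents $\le1$, and let $\sigma$ have exponents $\le\frac12$. If $d(\pi,I(\sigma))\ne0$, then $C(\pi,\sigma)$ holds.*

*Proof.* Fix $\delta$ with $m=m_1(\delta)\ge1$. We first show that
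$$m\le n_{1/2}(\delta)\qquad\text{if }\delta\neq\delta^\theta\text{, or if }\delta=\delta^\theta\text{ and }h>m. \tag{8}$$
If $\delta\ne\delta^\theta$, then $\pi_0=\delta^m\rtimes\pi_0'$ by (T1). By (G1), Lemma 6.1 applies with $s=1$. In the second case, $\delta^m\rtimes\pi$ is irreducible with tempered part $\delta^m\rtimes\pi_0$, by Proposition 5.1. It pairs with $I(\sigma)$ by Lemma 3.2(c), and Lemma 6.1 applies to it. This proves (8).

Now suppose that $m>n_{1/2}(\delta)$. By (8), $\delta$ is good for $\phi_\pi$ and $m_0(\delta)=m$. So $\delta\rtimes\pi=\pi^\sharp\oplus\pi^\flat$, and this representation pairs with $I(\sigma)$. Applying (8) to $\pi^\sharp$ shows that $\pi^\sharp$ does not pair with $I(\sigma)$. Hence $\pi^\flat$ does. Applying (8) to $\pi^\flat$ gives $m-1\le n_{1/2}(\delta)$, which is trivial if $m=1$. Thus $e(\delta)=1$. This proves $m_1-e\le n_{1/2}$.

Repeating this step for each $\delta$ with $e(\delta)=1$ gives $d(\widetilde\pi,I(\sigma))\neq0$, with $\widetilde\pi$ as in (7). By Proposition 3.3(a) we may remove the factors of exponent $1$ from $\widetilde\pi$, and then all factors of exponent $\frac12$ from $I(\sigma)$. Proposition 4.1 gives $\widetilde m_{1/2}\le n_0$, which is the remaining inequality. ∎

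*Proof of Theorem A.* Suppose that $C(\pi,\sigma)$ and $C(\sigma,\pi)$ hold. Proposition 6.3 gives $d(\pi,I(\sigma))\ne0$ and $d(I(\pi),\sigma)\ne0$. So $d(\pi,\sigma)\ne0$ by Proposition 3.3(c).

Conversely, suppose that $d(\pi,\sigma)\neq0$. We induct on the total number of factors in the two standard modules. Let $s$ be the largest exponent of $\pi$ and $\sigma$.

If $s\le1$, remove the factors of exponent $1$ from $\sigma$ by Proposition 3.3(a). This does not affect $C(\pi,\sigma)$, which then follows from Proposition 6.4. By symmetry $C(\sigma,\pi)$ also holds.

If $s\ge\frac32$, we may assume that $s$ is an exponent of $\pi$. Let $\pi^-$ and $\sigma^-$ be obtained by deleting all factors of exponent $s$. They are of Arthur type, and Proposition 3.3(a) gives
$$d(\pi^-,\sigma)\ne0,\qquad d(\pi,\sigma^-)\ne0 .$$
By induction $C(\pi^-,\sigma)$ and $C(\sigma,\pi^-)$ hold. These contain all the required inequalities except $m_s\le n_{s-1/2}$.

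Fix $\delta$ and put $m=m_s(\delta)$. Since $\pi$ is of Arthur type, $m_{s-1}(\delta)\ge m$. By (G1), $I(\pi)\cong(\delta_s)^m\times(\delta_{s-1})^m\rtimes X$ for some $X$. Lemma 6.1, applied to $(\pi,\sigma^-)$, gives $m\le n_{s-1/2}(\delta)$. ∎

*Proof of Corollary B.* We first pass to special orthogonal groups. An irreducible pair for special orthogonal groups is distinguished if and only if some irreducible pair above it, for the full groups, is distinguished. Indeed, for the smaller space $W$, the group $\mathrm O(W)/\mathrm{SO}(W)$ acts on the space of functionals. An eigenvector becomes invariant after twisting by $\det$ if necessary. Conversely, restriction gives a distinguished pair of constituents, and conjugation by the full orthogonal groups preserves distinction. Lying above is compatible with taking tempered parts. So Theorem A holds for special orthogonal groups.

The map $(\pi,\sigma)\mapsto(\pi_0,\sigma_0)$ identifies the Vogan L-packet with that of the tempered parts. It respects relevant pure inner forms and characters of component groups. The tempered packet has exactly one distinguished member, given by the root-number recipe [Wa2, BP, GI, At1]. That recipe is unchanged by adding summands $\phi\oplus\phi^\theta$, just as in the passage from tempered to generic parameters in [MW2, GI, At1]. The corollary now follows from Theorem A and (1). ∎
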